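\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\bbar}{\overline}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\osc}{osc}

\title[The unstable bundle and harmonic measure]{Irregularity of the unstable bundle and rigidity of harmonic measure in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

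\begin{document}

\begin{abstract}
We study the unstable bundle of the geodesic flow of a closed negatively curved $3$-manifold, with no pinching assumption. Unless the curvature is constant, the solution of the Riccati equation which represents this bundle satisfies no non-trivial polynomial equation with smooth coefficients on any set of positive measure. As an application, we prove the conjectures of Sullivan and Kaimanovich in dimension three: unless the curvature is constant, the harmonic measure at infinity is singular with respect to both the visibility measure and the Patterson--Sullivan measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed connected smooth Riemannian manifold of negative sectional curvature, and let $\varphi_t$ be its geodesic flow on $M=SN$, with generator $X$. This flow is Anosov: there is an invariant splitting
\[TM=\R X\oplus E_u\oplus E_s\]
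and, for a suitable metric on $M$, a number $\lambda>0$ such that
\[\forall t\geq0,\qquad \|d\varphi_{-t}|_{E_u}\|\leq e^{-\lambda t},\qquad \|d\varphi_{t}|_{E_s}\|\leq e^{-\lambda t}.\]
The space $E_u(z)$ is the graph of the second fundamental form $U(z)$ of a horosphere, and $U$ solves the Riccati equation $XU+U^2+R=0$, where $R$ is the Jacobi operator. In general $U$ has only a limited H\"older regularity \cite{Has}, and more regularity forces rigidity. For surfaces, $E_u\in C^2$ implies constant curvature, by Hurder--Katok \cite{HK} and Ghys \cite{Gh}. In higher dimension $E_u\in C^\infty$ implies that $g$ is locally symmetric, by Feres--Katok \cite{FK} and Benoist--Foulon--Labourie \cite{BFL} combined with Besson--Courtois--Gallot \cite{BCG}. Guillarmou and de Poyferr\'e \cite{GdP} gave Sobolev thresholds above which $E_u$ is smooth, and they located the singularities in phase space: $\WF(E_u)$ and $\WF(E_s)$ are conormal to the weak unstable and weak stable foliations respectively. The two bundles are thus singular in independent directions. We ask here how much of $U$ is singular when $g$ is not symmetric, and we use this independence to compare measures at infinity.The sphere at infinity of the universal cover $\tilde N$ carries three classical measure classes. The \emph{visibility measure} is the image of the volume of a unit tangent sphere, and corresponds to the Liouville measure. The \emph{Patterson--Sullivan measure} corresponds to the measure of maximal entropy. The \emph{harmonic measure} is the exit distribution of Brownian motion. They coincide when $g$ is locally symmetric, and it has been conjectured that no two of them are equivalent otherwise: by Katok \cite{Ka82} for the first two, by Sullivan \cite{Su} for the harmonic and visibility measures, and by Kaimanovich \cite{Kai} for the harmonic and Patterson--Sullivan measures. For surfaces this was proved by Katok \cite{Ka82,Ka88} and Ledrappier \cite{Le90}. A proof of Katok's conjecture in all dimensions appeared recently in the preprint \cite{OAI}. We know of no dimension above two in which either conjecture on harmonic measure has been settled. A discrete analogue, for finitely supported random walks in constant curvature, is the subject of the recent works \cite{Be,KT,Bo}.\\

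Our results concern all metrics of negative, non-constant curvature in dimension three. We first show (Theorem \ref{Thirreg}) that the three entries of $U$ are algebraically independent over the smooth functions: if $p_z$ is a non-zero polynomial depending smoothly on $z$, then
\[p_z(U(z))\neq0\quad\textrm{for almost every }z.\]
For instance, neither the mean curvature nor the Gauss--Kronecker curvature of the horospheres agrees with a smooth function on a set of positive measure.

We then deduce the conjectures of Sullivan and Kaimanovich in this dimension (Theorem \ref{Thharm}): \emph{on a closed $3$-manifold of negative, non-constant curvature, the harmonic measure is singular with respect to the visibility measure and to the Patterson--Sullivan measure}. Each of the three classes determines a cross-ratio. We form $n\times n$ determinants from its values on geodesics which follow a given one during the time interval $[-t,t]$, and let $\Delta_n(t)$ be their maximal size. Theorem \ref{Thirreg} implies that, along a sequence of times,
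\[\Delta_n(t)\geq e^{-Cn^{4/3}t}\ \textrm{ for the first two classes, whereas }\ \Delta_n(t)\leq e^{-cn^{3/2}t}\ \textrm{ for harmonic measure}.\]
The exponent $1+\frac13$ counts polynomials in the three entries of $U$. The exponent $1+\frac12$ counts harmonic functions, which are determined by functions of two variables.

To prove Theorem \ref{Thirreg}, we show that the equations satisfied by $E_s$ along unstable leaves vary smoothly along almost every stable leaf. They therefore reduce the structure group of the flow. If the reduced group is reductive, the reduction is smooth on all of $M$, and the topology of $S^2$ forces constant curvature. If it is not, it produces stable--unstable quadrilaterals which close up at all scales, and this is impossible.\\

Several ideas come from earlier work. Describing $E_s$ along unstable leaves in normal form goes back to Tsujii--Zhang \cite{TZ}. The preprint \cite{OAI} studies the polynomial relations among jets of leaves and of their densities. It also realizes formal stable--unstable rectangles by sampling on stable plaques, and Proposition \ref{nomixed} follows that strategy. The argument of \cite{OAI} rests on the equality of the Liouville and topological entropies, which is not available here, and we use none of its results. The count of harmonic functions adapts the method of Colding--Minicozzi \cite{CM} and Li \cite{Li}. We do not settle the conjectures in dimension four or more: both Section \ref{Secirreg} and Section \ref{Secupper} use $\dim N=3$.

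\section{Smoothness along the stable and unstable leaves}\label{Sectools}

From now on $\dim N=3$. We write $\alpha$ for the contact form, $\omega=d\alpha$, and $E=E_u\oplus E_s=\ker\alpha$. ``Almost every'' refers to the Liouville measure, or on a leaf to its volume. Each $\varphi_t$, $t\neq0$, is ergodic. The space $\mc O$ of oriented geodesics of $\tilde N$ consists of the pairs $(x,y)$ of distinct points at infinity, $x$ being the forward endpoint. It is a symplectic $4$-manifold, and the strong stable and unstable leaves project diffeomorphically onto the Lagrangian surfaces $\{x={\rm const}\}$ and $\{y={\rm const}\}$. We view flow-invariant objects on $M$ or on $\mc O$ as convenient.

If one follows strong leaves around the quadrilateral with vertices $(x_0,y_0)$, $(x,y_0)$, $(x,y)$, $(x_0,y)$, one returns to the initial orbit with a time shift $\pm c(x,y)$, where in terms of Gromov products
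\begin{equation}\label{defc}
c(x,y)=2\big((x|y)+(x_0|y_0)-(x|y_0)-(x_0|y)\big).
\end{equation}
By Stokes' formula this is, up to sign, the symplectic area of the quadrilateral \cite{Ot}.

We rescale the metric on $M$ so that the unit balls $W_u(z)$, $W_s(z)$ of the strong leaves are small. We call them \emph{plaques} and use exponential coordinates on them. The following facts are standard, see \cite{LMM,FH}. Both foliations are absolutely continuous. Each leaf carries a positive \emph{conditional density} of the Liouville measure, unique up to a constant factor. The plaques and their normalized conditional densities are uniformly bounded, and depend H\"older continuously on $z$, in every $C^k$. The maps $\varphi_{-t}:W_u(\varphi_tz)\to W_u(z)$ are $O(e^{-\lambda t})$ in every $C^k$. We set
\[W_u^t(z)=\varphi_{-t}W_u(\varphi_tz),\qquad W_s^t(z)=\varphi_{t}W_s(\varphi_{-t}z).\]
By bounded distortion, Lebesgue's density theorem holds on each leaf for these sets.

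\subsection{Invariant sections}

An \emph{equivariant bundle} is a smooth vector bundle over $M$ with a smooth linear lift of the flow. More generally, a \emph{$u$-bundle} is a measurable vector bundle with a linear lift of the flow, trivialized over each unstable plaque, such that the changes of trivialization and the lifts of $\varphi_t$, $|t|\leq1$, are uniformly bounded in every $C^k$. We define \emph{$s$-bundles} likewise. All statements below have a counterpart with time reversed.

If $f$ is a section of a $u$-bundle $\mc V$ over $W_u(z)$, let $L^tf$ be its image by the flow, restricted to $W_u(\varphi_tz)$. There is $C_0$, depending only on $\mc V$, such that the matrix of the lift of $\varphi_t$ and its inverse are $O(e^{C_0t})$ in every $C^r(W_u(\varphi_tz))$. If $f$ has zero $(k-1)$-jet at $z$, Taylor's formula and the chain rule give
\begin{equation}\label{flat}
\forall r\geq k,\qquad \|L^tf\|_{C^r}\leq C_re^{(C_0-\lambda k)t}\|f\|_{C^r}.
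\end{equation}

\begin{lemm}\label{net}
Let $\Lambda\geq0$ and $\lambda k>C_0+\Lambda$. There are $T\in\mathbb N$ and $\eps,C>0$ such that, for every $z$, every section $f$ over $W_u(z)$ and every $\eps$-dense set $S\subset W_u(\varphi_Tz)$,
\[\|L^Tf\|_{C^k}\leq\tfrac12e^{-\Lambda T}\|f\|_{C^k}+C\sup_S|L^Tf|.\]
\end{lemm}
\begin{proof}
Split $f$ into its Taylor polynomial of degree $k-1$ and a remainder. For $T$ large, \eqref{flat} bounds the image of the remainder by $\frac14e^{-\Lambda T}\|f\|_{C^k}$. The image of the polynomial is bounded by $C_T\|L^Tf\|_{C^{k-1}}$, since $L^T$ is invertible on jets. By interpolation, for every $\delta>0$,
\[\|L^Tf\|_{C^{k-1}}\leq\delta\|L^Tf\|_{C^k}+C_\delta\big(\sup_S|L^Tf|+\eps\|L^Tf\|_{C^1}\big).\]
Choose $\delta$ and then $\eps$ small, and absorb.
\end{proof}

\begin{defi}
A measurable invariant section or subbundle is \emph{$u$-smooth} if, for almost every $z$, it agrees almost everywhere near $z$ on the unstable leaf with a smooth one. It is \emph{regular} if it is both $u$-smooth and $s$-smooth.
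\end{defi}

The radius of the largest ball on which a smooth version exists grows exponentially along orbits. By Poincar\'e recurrence it is infinite, so a smooth version exists on almost every entire leaf. We always use that version. No uniform bound is assumed, but for sections it is automatic.

\begin{prop}\label{hartogs}
A regular section $\tau$ of an equivariant bundle agrees almost everywhere with a smooth section.
\end{prop}
\begin{proof}
Take $k$ large and $T,\eps$ from Lemma \ref{net} with $\Lambda=0$. Choose finitely many weak stable discs whose union meets every unstable plaque in an $\eps$-dense set. We choose them typical, so that $\tau$ is bounded on them and agrees with its unstable version at almost all of their points. By absolute continuity and Lemma \ref{net}, the function $b(z)=\|\tau\|_{C^k(W_u(z))}$ satisfies $b\circ\varphi_T\leq b/2+C$ almost everywhere. Recurrence gives $b\leq2C$. The same holds along stable leaves. By local product structure $\tau$ has a continuous version, which is then uniformly smooth along all unstable and weak stable leaves. Journ\'e's theorem \cite{Jo} concludes.
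\end{proof}

The next lemma is a linear version of non-stationary normal forms, compare \cite{KS}. The spaces $\mc P_z$ play the role of polynomials of bounded degree.

\begin{lemm}\label{poly}
Let $\mc V$ be a $u$-bundle. For arbitrarily large $\Lambda$ there are $k$ and, for almost every $z$, a finite-dimensional space $\mc P_z$ of smooth sections over $W_u(z)$ and a linear map $\pi_z:C^k(W_u(z);\mc V)\to\mc P_z$, measurable in $z$, such that for $t\in\mathbb N$
\[L^t\mc P_z=\mc P_{\varphi_tz},\qquad \|(L^t|_{\mc P_z})^{-1}\|=o(e^{\Lambda t}),\qquad \|L^t(f-\pi_zf)\|_{C^k}=O(e^{-\Lambda t}).\]
Here $\mc P_z$ is normed by the $(k-1)$-jet at $z$. Moreover $\pi_zf(z)=f(z)$.
\end{lemm}
\begin{proof}
Take $\Lambda>C_0$ such that $-\Lambda$ is not a Lyapunov exponent of $L=L^1$ on jets of any order, and take $\lambda k>C_0+\Lambda$. By Oseledets' theorem the space of $(k-1)$-jets splits as $J^+\oplus J^-$, with exponents above and below $-\Lambda$. Let $\iota e$ be the polynomial with jet $e$. The values of $\varrho=L\iota-\iota L$ have zero $(k-1)$-jet. By \eqref{flat}, for $e\in J^+$ the series
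\[\hat e=\iota e+\sum_{i\geq0}L^i\varrho L^{-i-1}e\]
converges in every $C^r$. It has jet $e$, and $L\hat e=\widehat{Le}$. Let $\mc P_z$ be the set of these sections, and let $\pi_zf=\hat e$, where $e$ is the $J^+$-component of the jet of $f$. If $f$ has jet $e\in J^-$, then
\[L^tf=\iota L^te+L^t(f-\iota e)+\sum_{i<t}L^{t-1-i}\varrho L^ie=O(e^{-\Lambda t}),\]
and $f(z)=0$ because $\Lambda>C_0$.
\end{proof}

\subsection{Envelopes}

Let $\mc V$ be a $u$-bundle and $\mc A\subset\mc V^*$ a measurable invariant subbundle. A \emph{relation} is a smooth section of $\mc V$, over an open subset of an unstable leaf, which is annihilated by $\mc A$ almost everywhere. Let $\mc N(z)$ be the space of values at $z$ of relations defined near $z$. The \emph{$u$-envelope} of $\mc A$ is the annihilator $\bbar{\mc A}=\mc N^\perp$.

\begin{lemm}\label{envelope}
The following hold.\\
1) $\bbar{\mc A}$ is the smallest $u$-smooth subbundle containing $\mc A$.\\
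2) There is $k$ with the following property. If a section $f$, of class $C^k$ along unstable leaves, is annihilated by $\mc A$ on a measurable set $S\subset M$, then $f(z)\in\mc N(z)$ for almost every $z\in S$.
\end{lemm}
\begin{proof}
Apply Lemma \ref{poly}, and let $\mc R_z\subset\mc P_z$ be the subspace of relations. We have $L\mc R_z\subset\mc R_{\varphi_1z}$, with equality almost everywhere by recurrence. By compactness of the unit sphere of $\mc P_z/\mc R_z$, there is a measurable $\eta(z)>0$ such that each element of this sphere, viewed as a linear form on $\mc A$, has norm at least $\eta(z)$ on a subset of $W_u(z)$ of relative measure at least $\eta(z)$.

Suppose that $f\in C^k(W_u(z);\mc V)$ is annihilated by $\mc A$ on a set whose relative measure in $W_u^t(z)$ tends to $1$. Then $L^t\pi_zf$ is $O(e^{-\Lambda t})$ on $\mc A$, over a subset of $W_u(\varphi_tz)$ of relative measure tending to $1$. Along a sequence of times for which $\eta(\varphi_tz)$ is bounded below, the class of $L^t\pi_zf$ in $\mc P/\mc R$ is therefore $O(e^{-\Lambda t})$. Applying $L^{-t}$ gives $\pi_zf\in\mc R_z$.

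With the density theorem this proves 2). It also shows that $\mc N(z)$ is the set of values of $\mc R_z$ at $z$. Thus $\mc N$ is measurable, and it has constant rank almost everywhere. Near a typical point of a leaf it is spanned almost everywhere by a fixed family of independent relations. Hence $\bbar{\mc A}$ is $u$-smooth and contains $\mc A$. If $\mc B\supset\mc A$ is $u$-smooth, the smooth sections of $\mc B^\perp$ are relations, so $\mc B\supset\bbar{\mc A}$.
\end{proof}

Elements of the envelope can be recovered by averaging elements of $\mc A$, with an error which decays as fast as we wish. Let $\mc V_0\subset\mc V$ be an invariant sub-$u$-bundle, and let $\mc A_0\subset\mc V_0^*$ be the restriction of $\mc A$.

\begin{prop}\label{sampling}
Let $\Lambda>0$, and let $b\geq1$ be a measurable function on $M$. For almost every $w$, there are $C>0$ and a set of times $t\in\mathbb N$ of density $>1/2$ with the following property, where $z=\varphi_tw$. Each $\ell_0\in\bbar{\mc A_0}(z)$ with $|\ell_0|\leq1$ is the restriction of $\ell(z)$, for a section $\ell$ of $\mc V^*$ over $W_u(z)$ with $\|\ell\|_{C^1}\leq C$. For each multi-index $|\beta|\leq1$ there is a section $a_\beta$ of $\mc A$ over $W_u(z)$, with $|a_\beta|\leq C/b$, such that for each fixed smooth section $f$ of $\mc V$ over $W_u(w)$
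\begin{equation}\label{sample}
\int_{W_u(z)}\cjg a_\beta,L^tf\cjd=\pl^\beta\cjg\ell,L^tf\cjd(z)+O(e^{-\Lambda t}).
\end{equation}
\end{prop}
\begin{proof}
The restriction of $\bbar{\mc A}$ to $\mc V_0$ has constant rank almost everywhere, so it is $u$-smooth. It contains $\mc A_0$, hence $\bbar{\mc A_0}$. We may thus take for $\ell$ a smooth section of $\bbar{\mc A}$. Use Lemma \ref{poly}, increasing $\Lambda$ if necessary. The linear form $f\mapsto\pl^\beta\cjg\ell,f\cjd(z)$ on $\mc P_z$ vanishes on $\mc R_z$. The quadratic form $\int b^{-1}\big|f|_{\mc A}\big|^2$ is positive definite on $\mc P_z/\mc R_z$. Representing the linear form by this scalar product, we get $a_\beta$ such that $\int\cjg a_\beta,f\cjd=\pl^\beta\cjg\ell,f\cjd(z)$ for $f\in\mc P_z$. The bounds on $\ell$ and $a_\beta$ are finite measurable functions of $z$, so they are uniform on a set of probability $>1/2$. We keep the times $t$ for which $\varphi_tw$ lies in this set. Then \eqref{sample} holds exactly for $\pi_wf$, and both of its sides are $O(e^{-\Lambda t})$ for $f-\pi_wf$.
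\end{proof}

\subsection{Taylor series of regular subbundles}

Proposition \ref{hartogs} does not apply to subbundles. As a substitute we use a measurable form of Journ\'e's theorem. A result of this kind is due to de la Llave \cite{dlL}; we include a proof.

\begin{lemm}\label{lusin}
Let $\tau$ be a measurable function on a product box of $\mc O$, which has a smooth version on almost every stable and almost every unstable leaf. For each $K$, it agrees with a $C^K$ function outside a set of arbitrarily small measure.
\end{lemm}
\begin{proof}
By Lusin's theorem, there are compact sets of stable leaves and of unstable leaves, of nearly full measure, on which the smooth versions vary continuously in $C^{K+1}$. Replace each set by the support of the measure restricted to it. The two versions then agree on the set $S$ of intersection points. Let $z\in S$ be a density point of $S$ in each of its two leaves, and take coordinates $(p,q)$ with these leaves as axes. Write $|f|_\delta$ for the supremum of $|f|$ on $S\cap\{|p|,|q|\leq\delta\}$, and $[f]$ for the supremum of the derivatives of order $K+1$ along the selected leaves.

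We claim that for each $\eta>0$, each small $\delta$ and each $f=\tau-P$ with $P$ a polynomial, there is a polynomial $P'$ of degree $\leq2K$ such that
\[|f-P'|_{\delta/2}\leq\eta|f|_\delta+C_\eta\delta^{K+1}[f].\]
Otherwise we get normalized counterexamples with $\delta\to0$, $|f|_\delta=1$ and $\delta^{K+1}[f]\to0$. After rescaling by $\delta$, the selected leaves converge to coordinate planes and become dense. On each of them $f$ is $C^1$-close to a polynomial of degree $\leq K$, which is bounded because $S$ becomes dense in the leaf. A subsequence therefore converges to a function which is a polynomial of degree $\leq K$ in $p$ and in $q$ separately. This is a contradiction.

Let $\delta_j=\sigma^j\delta_0$ and $P_0=0$. Obtain $P_{j+1}$ from $P_j$ by adding the terms of degree $\leq K$ of the polynomial $P'$ given by the claim for $\tau-P_j$ at scale $\delta_j$. The discarded terms gain a factor $C\sigma^{K+1}$ at the next scale. Put $e_j=\delta_j^{-K-1/2}|\tau-P_j|_{\delta_j}$, and let $n_j$ be one plus the norm of the coefficients of $P_j$. For $\sigma$ and then $\eta$ small,
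\[e_{j+1}\leq\tfrac12e_j+C\delta_j^{1/2}n_j,\qquad n_{j+1}\leq n_j+C\delta_j^{1/2}(e_j+n_j).\]
So $e_j$ and $n_j$ are bounded, and $P_j$ converges to a polynomial $P$ with $|\tau-P|_\delta=O(\delta^{K+1/2})$. Thus $\tau$ is approximately differentiable of order $K$ almost everywhere, which by \cite{LT} is equivalent to the conclusion.
\end{proof}

\begin{corr}\label{taylor}
A regular subbundle $F\subset E$, viewed on $\mc O$, has a formal Taylor series at almost every point. Near each compact disc in almost every stable or unstable leaf, there is a smooth subbundle with the same Taylor series as $F$ at almost every point of the disc.
\end{corr}
\begin{proof}
By Lemma \ref{lusin}, $F$ agrees on a large set with a $C^K$ subbundle, whose jets at the density points do not depend on any choice. The $j$-jets of its sections define an invariant subbundle $J^jF$ of an equivariant bundle. For $K$ large, Lemma \ref{envelope} applied to $\mc A=(J^jF)^\perp$ shows that $J^jF$ is regular. So the Taylor coefficients of $F$ are smooth along a typical leaf. Their tangential derivatives are given by the higher coefficients almost everywhere on that leaf, hence everywhere. Borel's lemma gives the extension.
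\end{proof}

\subsection{Jets of leaves}\label{Secjets}

Fix an integer $K$. Near each unstable plaque choose uniformly smooth Darboux coordinates $(p,q)\in\R^2\times\R^2$ on $\mc O$ in which the plaque lies in $\{q=0\}$. A surface transverse to the plaque is a graph $p=\Psi(q)$. A \emph{record} at the point $(\Psi(0),0)$ consists of the $(K+1)$-jet of $\Psi$ at $0$, with symmetric slope $Q=d\Psi(0)$, and the $K$-jet of a decoration. The decoration is either a density $e^{a(q)}dq$, normalized by $a(0)=0$, or a section over the surface of a fixed equivariant bundle.

A change of coordinates preserving $\{q=0\}$ acts on the records at a point by a polynomial map, of degree bounded in terms of $K$. Indeed the only matrix to be inverted is $\pl q'/\pl q$ at that point, which does not depend on the record. Any finite set of polynomial functions of the record thus lies in a finite-dimensional space stable under all such changes. This space defines a $u$-bundle $\mc V$. When the decoration is a section, we use only functions which are linear in it. The evaluations at the records of stable leaves will span our subbundle $\mc A\subset\mc V^*$. In the same way, graphs $q=\Psi'(p)$ with slope $P=d\Psi'(0)$ have records along stable plaques, and these give an $s$-bundle $\mc V'$.

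Now fix $w=(x_0,y_0)$ and Darboux coordinates with $W_u(w)\subset\{q=0\}$ and $W_s(w)\subset\{p=0\}$. We identify an endpoint $x$ near $x_0$ with the point where its stable leaf meets the $p$-axis, and similarly for $y$. For $x\in W_u^t(w)$ and $y\in W_s^t(w)$, the two leaves meet at a point $(p_*,q_*)=O(e^{-\lambda t})$. Replacing the leaves and their decorations by Taylor polynomials changes their values and slopes there by $O(e^{-K\lambda t})$. After this replacement they are smooth functions of the two records. By H\"older continuity, the jets of the leaves and of their conditional densities are exponentially close to those at $w$. We can therefore replace a smooth function of these jets by a Taylor polynomial of high degree, with the same error. The result is a finite sum $\sum f_i\otimes f_i'$ of products of smooth sections of $\mc V$ and $\mc V'$, to which Proposition \ref{sampling} applies in each variable.

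The first application expresses the independence of the two kinds of singularities.

\begin{prop}\label{regular}
Let $\mc W$ be an equivariant bundle and $\mc A_0\subset\mc W^*$ a continuous invariant subbundle, uniformly smooth along stable leaves. Then its $u$-envelope is regular.
\end{prop}
\begin{proof}
Let $\mc N=\bbar{\mc A_0}^\perp$, and let $\bbar{\mc N}$ be its $s$-envelope. It suffices to show that $\bbar{\mc A_0}$ annihilates $\bbar{\mc N}$, for then $\mc N=\bbar{\mc N}$.

Decorate the stable leaves with sections $s$ of $\mc A_0$, and the typical unstable leaves with sections $s'$ of $\mc N$. We have $\cjg s,s'\cjd=0$ at the intersection point. If $r,r'$ are the two records, the discussion above gives
\begin{equation}\label{pairing}
\sum_if_i(r)f_i'(r')=O\big(e^{-K\lambda t}\|s\|_{C^{K+1}}\|s'\|_{C^{K+1}}\big).
\end{equation}
For arbitrary records at $x=y=0$, the left side equals $\cjg s(w),s'(w)\cjd$, because two surfaces through $w$ meet at $w$.

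The linear functions of the value of $s$ form a subbundle $\mc V_0=\mc W$ of $\mc V$, and likewise $\mc W^*\subset\mc V'$. Apply Proposition \ref{sampling} with $\beta=0$ on both sides, at a common time $t$, to unit vectors $\ell_0\in\bbar{\mc A_0}(\varphi_tw)$ and $\ell'_0\in\bbar{\mc N}(\varphi_{-t}w)$. Choose the weights $b$ so that the averaged elements come from sections bounded in $C^{K+1}$ on plaques. Transported to the neighborhood of $w$, these sections are $O(e^{C_0t})$ in $C^{K+1}$, with $C_0$ depending only on $\mc W$. Averaging \eqref{pairing}, with $\Lambda$ large in terms of $K$, gives
\[\cjg\varphi_{-t}\ell_0,\varphi_t\ell_0'\cjd=O(e^{(2C_0-K\lambda)t}).\]
So the pairing between $\bbar{\mc A_0}(w)$ and $\bbar{\mc N}(w)$ has norm $O(e^{(4C_0-K\lambda)t})$. Take $K\lambda>4C_0$ and let $t\to\infty$.
\end{proof}

\section{Irregularity of the stable and unstable bundles}\label{Secirreg}

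\subsection{Mixed Lagrangian planes}

We first exclude the one structure to which Proposition \ref{hartogs} will not apply. We use repeatedly that a measurable invariant morphism between bundles with no common Lyapunov exponent vanishes almost everywhere.

\begin{prop}\label{nomixed}
There is no regular Lagrangian subbundle $F\subset E$ whose two Lyapunov exponents are opposite.
\end{prop}
\begin{proof}
Suppose that $F$ exists. Then $F=F_u\oplus F_s$, with lines $F_u\subset E_u$ and $F_s\subset E_s$. By continuity this holds at every point of a typical leaf. We shall show that $c$ vanishes on quadrilaterals with sides along $F_u$ and $F_s$, however long the unstable side is.

\medskip
\textbf{Step 1: the affine structure.} By Corollary \ref{taylor}, the Lie bracket defines an invariant morphism $\Lambda^2F\to E/F$. It vanishes, since $\Lambda^2F$ has exponent zero. So $F$ is formally a Lagrangian foliation. The formula
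\[\omega(\nabla_VV',\cdot)=i_Vd(i_{V'}\omega),\qquad V,V'\textrm{ sections of }F,\]
defines the usual connection along $F$, for which Hamiltonian fields of first integrals are parallel. On a typical unstable leaf, $F_u$ and $\nabla$ are smooth. The curvature $F_u\otimes F_u\to F/F_u$ of the integral curves of $F_u$ is invariant, hence zero. These curves are thus geodesics of $\nabla$. We call them \emph{lines} and parametrize them affinely.

We claim that $F_s$ is parallel along lines. Take local coordinates in which the unstable leaf is $\{q=0\}$ and, along it, $F_u=\R\pl_{p_1}$ and $F=\R\pl_{p_1}\oplus\R\pl_{q_2}$. Write the stable leaves as $p=\Psi_x(q)$, with $\Psi_x(0)=x$ and slope $Q(x)$. Then $Q_{22}=0$, and $F_s$ is spanned by $\pl_{q_2}+Q_{12}\pl_{p_1}$. The Jacobian $j(x,q)$ of $x\mapsto\Psi_x(q)$ is, up to a smooth factor, the conditional density on the stable leaf of $x$. So $\pl_qj$ is continuous. For a test function $\psi$, differentiate the identity $\int\psi(\Psi_x(q))j(x,q)\,dx=\int\psi$ in $q_2$ at $q=0$. This gives
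\[\pl_{x_1}Q_{12}=\pl_{q_2}j(x,0)\]
in the sense of distributions. Hence $F_s$ is $C^1$ along lines. Its covariant derivative is an invariant morphism $F_u\otimes F_s\to F/F_s$, which vanishes.

\medskip
\textbf{Step 2: a formal family of surfaces.} We work on the universal cover. Let $D$ be a disc in a typical stable leaf which is a flow box for $F_s$. Extend $F$ near $D$ by Corollary \ref{taylor}. The extension is Lagrangian and involutive to infinite order along $D$. By the proof of Frobenius' theorem it has two independent first integrals $H_1,H_2$, to infinite order along $D$, with $H_2|_D=0$. The level sets of $H_1|_D$ are the integral arcs of $F_s$. Let $Y_j\in\ker\alpha$ be the vector fields with $i_{Y_j}\omega=dH_j$. To infinite order along $D$ they commute, span $F$ and are parallel. The field $Y_2$ is tangent to $D$. For small $u$, set
\[\mc Y_u=e^{uY_1}(D).\]
For typical $z\in D$, let $\gamma_z(u)$ be the line through $z$ with initial velocity $Y_1+\theta Y_2\in F_u(z)$, where $\theta=\theta(z)$. This velocity is the $E_u$-component of $Y_1$, so it is bounded. Formally, $\gamma_z(u)=e^{uY_1}e^{u\theta Y_2}z$. We record two properties.
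\begin{itemize}
\item[(a)] The pull-back $\beta$ of $\alpha$ to $\{(z',u):z'\in\mc Y_u\}$ is $u\,dH_1$. In particular $u\,d\beta=du\wedge\beta$.
\item[(b)] Modulo $O(u^\infty)$, the point $\gamma_z(u)$ lies on $\mc Y_u$, and $F_s$ is tangent to $\mc Y_u$ there.
\end{itemize}
Property (a) follows from $\mc L_{Y_1}\alpha=dH_1$ and $\alpha|_D=0$. The tangency in (b) holds because $F_s$ and $\R Y_2$ are both parallel along $\gamma_z$.

\medskip
\textbf{Step 3: bounds on the Taylor coefficients.} Using the normal exponential map of $\varphi_{-t}D$, write $\varphi_{-t}\mc Y_u$ as the graph of a formal series $\sum_{k\geq1}\Phi_k^tu^k$. The coefficients are sections of the $s$-bundle $TM/E_s$. Let $D'\Subset D$. We claim that for all $k,r$, all $z\in D'$ and all large $t\in\mathbb N$,
\begin{equation}\label{boundPhi}
\|\Phi_k^t\|_{C^r(W_s(\varphi_{-t}z))}\leq C_{k,r}e^{-k\lambda t}.
\end{equation}
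Assume this for the indices below $k$ and all $r$. Take $r$ large, and take $T,\eps$ from Lemma \ref{net}, with time reversed, for the $C^r$ norm and $\Lambda=k\lambda$. The difference $\Phi_k^{t+T}-L^T\Phi_k^t$ is a polynomial, with uniformly smooth coefficients, in the derivatives of the $\Phi_j^t$ with $j<k$. It has weight $k$ if $\Phi_j^t$ is given weight $j$. So it is $O(e^{-k\lambda t})$ in $C^r$.

Choose finitely many typical weak unstable discs whose union $S$ meets every stable plaque in an $\eps$-dense set. By absolute continuity, we can arrange that $S$ meets each $\varphi_{-t}D$, $t\in\mathbb N$, only at images of points where (b) holds. On these discs the lines solve a fixed smooth geodesic equation. At a point of $S\cap\varphi_{-t}D$ the transported line has speed $O(e^{-\lambda t})$, so its $j$-th Taylor coefficient is $O(e^{-j\lambda t})$. Write this line as $(p(u),q(u))$, with $p$ normal and $q$ tangential. By (b) we have, formally,
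\[p(u)=\sum_{j\geq1}\Phi_j^t(q(u))u^j.\]
The coefficient of $u^k$ and the induction hypothesis give $\Phi_k^t=O(e^{-k\lambda t})$ on $S$. By Lemma \ref{net}, the left side $b_t$ of \eqref{boundPhi} satisfies $b_{t+T}\leq\frac12e^{-k\lambda T}b_t+Ce^{-k\lambda t}$. This proves \eqref{boundPhi}.

\medskip
\textbf{Step 4: an actual family of surfaces.} Fix any $u_1>0$ and a large integer $K$. For $|u|\leq u_1$ and $t$ large, let $\mc Y_u^t$ be the graph of $\sum_{k\leq K}\Phi_k^tu^k$. By \eqref{boundPhi}, this is a polynomial in the small variable $e^{-\lambda t}u$, with uniformly smooth coefficients. Taylor's formula in this variable shows that $\varphi_{-1}\mc Y_u^t$ is carried onto $\mc Y_u^{t+1}$ by a translation $\vartheta_t$ in the normal fibers which is $O(e^{-K\lambda t})$ in $C^4$, jointly in the point and in $u$. For $t'>t$, the map
\[\varphi_{t'-t}\circ(\vartheta_{t'-1}\varphi_{-1})\circ\cdots\circ(\vartheta_t\varphi_{-1})\]
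sends $\mc Y_u^t$ to $\varphi_{t'-t}\mc Y_u^{t'}$. When $t'$ increases by one, it changes by $O(e^{C_1(t'-t)-K\lambda t'})$ in $C^3$, where $C_1$ depends only on the flow. For $K\lambda>C_1$ these maps converge. After shrinking $D'$ slightly, we obtain a $C^3$ family of immersed discs $\mc Z_u=\lim\varphi_t\mc Y_u^t$, with $\mc Z_0=D'$. For all large $t$, the family $\varphi_{-t}\mc Z_u$ consists of graphs $O(e^{-K\lambda t})$-close to $\mc Y_u^t$ in $C^3$.

Transport from time $t$ to a fixed time multiplies errors by at most $e^{C_2t}$, with $C_2$ independent of $K$. The identity $u\,d\beta=du\wedge\beta$ holds on the family $\mc Y_u^t$ up to $O(e^{-(K-2)\lambda t})$, and $\alpha$ is invariant. For $K$ large it therefore holds exactly on the family $\mc Z_u$.

Next let $z\in D'$ be typical. Take $t\to\infty$ along times at which $F$ and $\nabla$ are bounded in $C^{K+2}$ on $W_u(\varphi_{-t}z)$. The line $\varphi_{-t}\gamma_z$ has speed $O(e^{-\lambda t})$, so it is defined for $|u|\leq u_1$. By Taylor's formula it satisfies (b) relative to $\mc Y_u^t$, up to $O(e^{-K\lambda t})$. We conclude that
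\begin{equation}\label{exact}
\gamma_z(u)\in\mc Z_u,\qquad F_s(\gamma_z(u))\subset T\mc Z_u,\qquad |u|\leq u_1.
\end{equation}
At the same times, the integral curve of $F_u$ through $\varphi_{-t}z$ leaves a ball of fixed radius. Hence $\gamma_z(\R)$ is unbounded in the unstable leaf of $z$.

\medskip
\textbf{Step 5: the contradiction.} By \eqref{exact}, the map $z\mapsto\gamma_z(u)$ agrees almost everywhere with the weak unstable holonomy from $D'$ to $\mc Z_u$. We use this holonomy to define it for every $z$, on a slightly smaller flow box. It is a homeomorphism onto an open subset of $\mc Z_u$, and by continuity it keeps each point on its strong unstable leaf.

The form $\beta$ vanishes on $D'$ and along typical lines. Thus $\beta=0$ at $u=0$, and $\beta/u$ is a closed $C^1$ form, say $\beta=u\,d\tilde H$ with $\tilde H\in C^2$. The function $\tilde H$ is constant along lines. On $D'$ we have $d\tilde H=\omega(\gamma_z'(0),\cdot)=dH_1$. So we can normalize it by $\tilde H(\gamma_z(u),u)=H_1(z)$.

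Fix $u\neq0$. At a point of $\mc Z_u$ where $d\tilde H\neq0$, its kernel is the line $T\mc Z_u\cap\ker\alpha$. By \eqref{exact} this line lies in $E_s$ at a dense set of such points, hence at all of them. By Sard's theorem, $z\mapsto\gamma_z(u)$ maps almost every level arc of $H_1$ into a single strong stable leaf. By continuity this holds for every level arc.

Take a typical point $z=(x_0,y_0)$ of $D'$ and another point $(x_0,y)$ on the same arc. Let $x(u)$ be the forward endpoint of $\gamma_z(u)$. We have shown that the corresponding quadrilateral closes up, so $c(x(u),y)=0$. This holds for all $u$, since $u_1$ was arbitrary. As $\gamma_z$ is unbounded, $x(u)\to y_0$ along a sequence. Then $c(x(u),y)\to-\infty$ by \eqref{defc}, a contradiction.
\end{proof}

\subsection{The structure group}

Let $\mc W_d(z)$ be the space of homogeneous polynomial functions of degree $d$ on the cone of Lagrangian bivectors of $E(z)$. This is an equivariant bundle. Let $\mc A_d\subset\mc W_d^*$ be the line spanned by evaluation at a bivector of $E_s$.

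\begin{theo}\label{Thirreg}
Let $(N,g)$ be a closed connected smooth $3$-manifold whose sectional curvature is negative and not constant, and let $d\geq1$.\\
1) The $u$-envelope of $\mc A_d$ is $\mc W_d^*$. In other words, on almost every unstable leaf, $E_s$ satisfies no non-zero local polynomial equation with smooth coefficients.\\
2) Let $p_z$ be a polynomial of degree $\leq d$ on the symmetric endomorphisms of $z^\perp$, depending smoothly on $z$ in an open subset of $M$. Then for almost every $z$, the equality $p_z(U(z))=0$ implies $p_z=0$.
\end{theo}
\begin{proof}
The flip $z\mapsto-z$ preserves the Liouville measure, reverses the flow and exchanges $E_u$ and $E_s$. So 2) follows from 1) and Lemma \ref{envelope}, after homogenizing $p_z$. We prove 1).

Consider the bundles associated with $E$ by algebraic representations of $\Sp=\Sp(4,\R)$. Orbits of real algebraic groups are locally closed. By ergodicity, a finite family of regular subbundles of such bundles therefore takes its values almost everywhere in a single orbit $\Sp/G$, see \cite{Zi}. Choose the family so that $G$ has minimal dimension, and then a minimal number of components. Its stabilizer $G_z\subset\Sp(E(z))$ then preserves each regular subbundle almost everywhere. Conversely, a $G$-invariant vector or subspace in a representation defines a regular section or subbundle. Indeed, the orbit is open in its closure, so the smooth version of the family stays in it near a typical point of a leaf.

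The flip permutes the regular subbundles, so it conjugates $G_z$ to $G_{-z}$. Let $A_z^t$ act by $e^{\chi t}$ on the Oseledets space of $E(z)$ with exponent $\chi$. Since measurable invariant subbundles split along Oseledets spaces, $A_z^t\in G_z$.

\medskip
\textbf{The group $G$ is reductive.} Otherwise, let $V_z\subsetneq E(z)$ be the space fixed by the unipotent radical of $G_z$. Its symplectic orthogonal $V_z^\omega$ is non-zero and invariant under the radical, so it contains a fixed vector. Thus $F=V\cap V^\omega$ is a non-zero regular isotropic subbundle. It is invariant under the flip, so its Lyapunov spectrum is symmetric. It is then Lagrangian with opposite exponents, against Proposition \ref{nomixed}.

\medskip
\textbf{The reduction is defined everywhere.} A reductive subgroup is the stabilizer of a vector with closed orbit in some representation \cite[Theorem 3.8]{BHC}. The corresponding regular section is smooth by Proposition \ref{hartogs}. It takes its values in this closed orbit at every point, so it defines a smooth invariant $G$-structure on $E$.

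In the frames of this structure, the pair $(E_u,E_s)$ lies almost everywhere in one $G$-orbit. We claim that this orbit is closed in the space of transverse pairs of Lagrangian planes. At a typical point, $A_z^t$ defines a parabolic subgroup $U_+Z$ of $G_z$, which is cocompact. Here $Z$ centralizes $A_z^t$ and fixes both planes, while $U_+$ is unipotent and fixes $E_u$. The orbit $U_+E_s$ is closed in the affine space of Lagrangian planes transverse to $E_u$, as is any orbit of a unipotent group on an affine variety. The claim follows. By continuity, $(E_u,E_s)$ lies in this orbit at every point of $M$.

The tangent space to the Lagrangian Grassmannian at $E_s$ is $S^2E_u$. Let $\mathfrak a(z)\subset S^2E_u(z)$ be the tangent space to the orbit $G_zE_s(z)$. It is a continuous invariant subbundle, and the pairs $(E_u(z),\mathfrak a(z))$ are all isomorphic. We discuss its rank.

\medskip
If the rank is $0$, the orbit is finite. Then $E_s$ is a continuous section of a smooth finite covering contained in the Grassmann bundle, so it is smooth, and so is $E_u$. In dimension three this implies constant curvature \cite{FK,BFL,BCG}.

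If the rank is $1$ or $2$, then $\mathfrak a$ or its annihilator is a continuous line of quadratic forms of constant type. On a fiber $S^2$ of $SN\to N$ the bundle $E_u$ is isomorphic to $TS^2$, which has no continuous field of lines or of pairs of lines. So these forms are definite, and the flow preserves a continuous conformal structure on $E_u$. A closed negatively curved manifold of dimension at least three whose geodesic flow is uniformly quasiconformal has constant curvature \cite{Yu}, see also \cite{Sa}.

The rank is therefore $3$, and $G_zE_s(z)$ is open in the Lagrangian Grassmannian. By Proposition \ref{regular}, the bundle $\bbar{\mc A_d}^\perp$ is regular, hence $G_z$-invariant. Its elements vanish at $E_s$, so they vanish on an open set and are zero.
\end{proof}

\section{Rigidity of harmonic measure}

\begin{theo}\label{Thharm}
Let $(N,g)$ be a closed connected smooth $3$-manifold whose sectional curvature is negative and not constant. Then the harmonic measure on the sphere at infinity is singular with respect to the visibility measure and to the Patterson--Sullivan measure.
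\end{theo}

By Ledrappier's characterization of the equality case \cite{Le88}, it follows that the entropy of Brownian motion on $\tilde N$ is strictly smaller than the product of its linear drift and the topological entropy $h$.

\subsection{Three kernels}

We recall the classical facts that we need, see \cite{AS,An,Kai,Le95}. Each of the three measure classes is invariant and ergodic under $\pi_1(N)$, so any two are equivalent or singular. Each contains a measure $\nu$ for which $\Theta\,\nu\otimes\nu$ is an invariant ergodic measure on $\mc O$, with a positive continuous kernel $\Theta$. For the visibility class this is the Liouville measure $|\omega^2|$, and we write $\Theta_L$ for the kernel. For the Patterson--Sullivan class the kernel is $\Theta_{PS}=e^{2h(x|y)}$. For the harmonic class it is the Na\"im kernel $\Theta_H$. The Martin kernel $k_y$ is a positive harmonic function on $\tilde N$ which tends to $0$ at every point at infinity other than $y$, and
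\begin{equation}\label{naim}
\lim_{\xi\to x}\frac{k_y(\xi)}{k_{y_0}(\xi)}=\frac{\Theta_H(x,y)}{\Theta_H(x,y_0)}.
\end{equation}

Fix a typical point $w$, with endpoints $(x_0,y_0)$. To each kernel we associate the cross-ratio
\[\kappa(x,y)=\frac{\Theta(x,y)\Theta(x_0,y_0)}{\Theta(x,y_0)\Theta(x_0,y)}.\]
If two classes are equivalent, their invariant measures on $\mc O$ are proportional. The quotient of their kernels is then almost everywhere a product of a function of $x$ and a function of $y$, so their cross-ratios are equal. Define
\[\Delta_n(\kappa,t)=\sup\Big|\det\Big(\iint\kappa(x,y)\,d\mu_i(x)\,d\mu_j'(y)\Big)_{1\leq i,j\leq n}\Big|,\]
where $\mu_i$ and $\mu_j'$ range over signed measures of total variation at most $1$ on $W_u^t(w)$ and $W_s^t(w)$. Theorem \ref{Thharm} follows by taking $n$ large in the next two propositions.

\subsection{Lower bound for the geometric kernels}

\begin{prop}\label{lower}
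Assume that the curvature is not constant, and let $\kappa$ be $\kappa_L$ or $\kappa_{PS}$. There is $C>0$ such that for every $n$
\[\limsup_{t\to\infty}\tfrac1t\log\Delta_n(\kappa,t)\geq-Cn^{4/3}.\]
\end{prop}
\begin{proof}
We use the setting of Section \ref{Secjets}, with the leaves decorated by their conditional densities $e^{a_x(q)}dq$ and $e^{a'_y(p)}dp$.

\medskip
\textbf{The kernels as functions of the records.} Since $|\omega^2|=\Theta_L\,\nu\otimes\nu$, the conditional measure on a leaf of either foliation is $\Theta_L\nu$. Hence $\Theta_L$ is the product of the two conditional densities divided by $|\omega^2|$, at the intersection point. In coordinates,
\[\kappa_L(x,y)=\frac{\exp\big(a_x(q_*)+a'_y(p_*)-a_0(y)-a'_0(x)\big)}{\det\big(1-d\Psi_x(q_*)\,d\Psi'_y(p_*)\big)}.\]
Also $\kappa_{PS}=e^{hc}$, with $c=\pm\oint p\,dq$. We take the sides of the quadrilateral to be graphs over straight segments. Applied to Taylor polynomials, these formulas define smooth functions $\mathbf k_L$ and $\mathbf k_{PS}$ of two arbitrary records near those at $w$. At $x=y=0$ the two surfaces meet at the origin, so
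\begin{equation}\label{kL}
\mathbf k_L=\det(1-QP)^{-1}.
\end{equation}
The intersection point satisfies $p_*=x+Qq_*$ and $q_*=y+Pp_*$ up to terms of second order in $(x,y)$. Up to terms of third order, the area is $x\cdot q_*+\frac12Qq_*\cdot q_*-\frac12Pp_*\cdot p_*$. Thus $\mathbf k_{PS}-1$ vanishes to second order along $x=y=0$, and there
\begin{equation}\label{kPS}
\pl_x\pl_y\mathbf k_{PS}=\pm h(1-PQ)^{-1}.
\end{equation}
Neither \eqref{kL} nor \eqref{kPS} involves the higher jets.

\medskip
\textbf{The rank of these expressions.} Let $\mc D_d$ be the space of constant coefficient differential operators of order $\leq d$, evaluated at $0$, on symmetric $2\times2$ matrices. It has dimension $\binom{d+3}3$. Write the eigenvalues of $PQ$ as $\rho e^{\pm i\theta}$. Then $\rho^2=\det Q\det P$, and $\rho\cos\theta=\frac12\tr PQ$ is the scalar product of $Q$ with the adjugate of $P$ for the non-degenerate quadratic form $\det$ on $\R^3$. The part of bidegree $(m,m)$ of $\det(1-QP)^{-\tau}$ is $\rho^mC_m^\tau(\cos\theta)$, where $C_m^\tau$ is the Gegenbauer polynomial. In terms of Legendre polynomials \cite[18.18.16]{NIST},
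\[C_m^\tau=\sum_{0\leq j\leq m/2}(2m-4j+1)\frac{(\tau)_{m-j}(\tau-\frac12)_j}{(\frac32)_{m-j}\,j!}\,\mathsf P_{m-2j}.\]
By the addition theorem for spherical harmonics, after complexification, the $j$-th term pairs non-degenerately the $j$-th irreducible component of the polynomials of degree $m$ on $\R^3$, provided its coefficient is non-zero. All the coefficients are non-zero at $\tau=1$. For $m\geq1$, so are their derivatives at $\tau=0$, which give $\frac1m\tr(PQ)^m$.

Hence $\det(1-QP)^{-1}$ and $\tr(1-PQ)^{-1}$ define non-degenerate bilinear forms on $\mc D_d$. The second is, up to a constant, the sum of the two diagonal blocks of the form defined by \eqref{kPS} on $\R^2\otimes\mc D_d$. So both \eqref{kL} and \eqref{kPS} define a bilinear form $B$ of rank at least $\frac12\binom{d+3}3$. Choose $d\leq Cn^{1/3}$ such that this rank exceeds $n$.

\medskip
\textbf{Sampling.} Take $K$ large. As in Section \ref{Secjets}, on $W_u^t(w)\times W_s^t(w)$ the cross-ratio $\kappa$ agrees up to $O(e^{-K\lambda t})$ with a Taylor polynomial $\sum f_i\otimes f_i'$ of $\mathbf k$, evaluated at the two records. We take its degree $d'$ to be at least $2d+2$. Let $\mc V_0\subset\mc V$ be the bundle of polynomials of degree $\leq d'$ in the slope $Q$. By Theorem \ref{Thirreg}, the $u$-envelope of the evaluation at $E_s$ is all of $\mc V_0^*$. By the flip, the same holds on the other side.

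At a point $z$, identify $\mc D_d$ with the derivatives at $E_s(z)$ on the affine space of Lagrangian planes transverse to $E_u(z)$. This gives an invariant subbundle of $\mc V_0^*$, on which $\varphi_{\pm t}$ has norm $O(e^{Cdt})$, with $C$ independent of $d$ and $K$. Apply Proposition \ref{sampling} on both sides, at a common time $t$, to orthonormal bases of $\mc D_d$ at $\varphi_{\pm t}w$. We use $\beta=0$ for $\kappa_L$ and $|\beta|=1$ for $\kappa_{PS}$. Since $\mc A$ is spanned by the evaluation at the record, the averages are signed measures $\mu_i$ on $W_u^t(w)$ and $\mu'_j$ on $W_s^t(w)$, of bounded total variation.

Take $\Lambda$ large in terms of $K$ and $d'$. By \eqref{sample}, the matrix of $\kappa_L$, respectively of $\kappa_{PS}-1$, against these measures is
\[B(\varphi_{-t}\,\cdot\,,\varphi_t\,\cdot\,)+O(e^{-K\lambda t}).\]
In the second case the terms in which a derivative falls on $\ell$ are zero, because $\mathbf k_{PS}-1$ vanishes to second order. The first $n+1$ singular values of the main term are at least $ce^{-C'dt}$, with $C'$ independent of $d$ and $K$. Choose $K\lambda>C'd$. The constant $1$ contributes a matrix of rank at most one, so the first $n$ singular values of the matrix of $\kappa$ are at least $\frac c2e^{-C'dt}$ for large $t$. Some $n\times n$ minor is then at least $c'e^{-C'dnt}$.
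\end{proof}

\subsection{Upper bound for the Na\"im kernel}\label{Secupper}

\begin{prop}\label{upper}
There is $c>0$ such that for every large $n$
\[\limsup_{t\to\infty}\tfrac1t\log\Delta_n(\kappa_H,t)\leq-cn^{3/2}.\]
\end{prop}
\begin{proof}
By geometrization \cite{MT}, the orientation cover of $N$ carries a hyperbolic metric. We identify $\tilde N$ with the upper half-space, so that $g$ is bi-Lipschitz to the hyperbolic metric and $x_0=0$, $y_0=\infty$. Let $B(\xi,r)$ denote the part of a Euclidean ball lying in the half-space. By the Morse lemma there is $c_0>0$ such that the endpoints of $W_u^t(w)$ and $W_s^t(w)$ satisfy $|x|\leq Ce^{-c_0t}$ and $|y|\geq e^{c_0t}/C$. Harmonic functions are always taken for $g$.

Let $v_1,v_2$ be positive harmonic functions on $B(\xi,r)$ which tend to $0$ on the part of its boundary at infinity, if there is one. The center $\xi$ is any point of the closed half-space. Then
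\begin{equation}\label{harnack}
\sup_{B(\xi,r/C)}v_1/v_2\leq C\inf_{B(\xi,r/C)}v_1/v_2,
\end{equation}
with a uniform constant. For $\xi$ at infinity this is the boundary Harnack inequality of Anderson--Schoen and Ancona \cite{AS,An}; their cones and our half-balls are nested in each other up to bounded shifts, again by the Morse lemma. The general case follows from this one if the height of $\xi$ is much smaller than $r$, and from the interior Harnack inequality otherwise.

Let $f=v/k_\infty$ be bounded, with $v$ harmonic. Apply \eqref{harnack} to $(\sup f-f)k_\infty$ and to $(f-\inf f)k_\infty$, each against $k_\infty$, and iterate. We get a uniform $\sigma\in(0,1)$ such that
\begin{equation}\label{oscil}
\osc_{B(\xi,\sigma r)}f\leq\tfrac18\sup_{B(\xi,r)}|f|.
\end{equation}
By the maximum principle for $Ck_\infty\pm v$, the supremum of $|f|$ on $B(0,r)$ equals its supremum on the hemisphere of radius $r$.

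Let $f_y$ be the multiple of $k_y/k_\infty$ with boundary value $1$ at $0$. By \eqref{naim} its boundary values are $\kappa_H(\cdot,y)$. By \eqref{harnack} it is uniformly bounded on $B(0,1)$ for $|y|$ large. Given the measures $\mu_j'$, set for $a\in\R^n$ and $r\leq1$
\[f^a=\sum_ja_j\int f_y\,d\mu_j'(y),\qquad \|a\|_r=\sup_{B(0,r)}|f^a|.\]
Let $\rho=Ce^{-c_0t}$ be such that the measures $\mu_i$ are supported in $\{|x|<\rho\}$. We may assume that $\|\cdot\|_\rho$ is a norm, since otherwise the determinant is zero. For $\rho\leq r\leq1$, let $\Omega_r\subset\R^n$ be the unit ball of $\|\cdot\|_r$. We have $\vol\Omega_1\geq c_n>0$.

Let $J\geq2$ and $r'=(1-1/J)r\geq\rho$. Choose a $\sigma r/J$-dense subset $S$ of the hemisphere of radius $r'$, with at most $CJ^2$ points. By \eqref{oscil} and the maximum principle,
\[\|a\|_{r'}\leq\max_S|f^a|+\tfrac18\|a\|_r.\]
Cut $[-1,1]$ into eight equal intervals, and partition $\Omega_r$ according to the intervals containing the values of $f^a$ on $S$. Each piece has diameter at most $1/2$ for $\|\cdot\|_{r'}$. Therefore
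\[\vol\Omega_r\leq8^{CJ^2}2^{-n}\vol\Omega_{r'}\leq2^{-n/2}\vol\Omega_{r'}\]
if $J$ is a small constant times $\sqrt n$. Between the radii $1$ and $\rho$ this step can be taken at least $\frac J2\log(1/\rho)-1$ times. Hence $\vol\Omega_\rho\geq c_n'\rho^{-c_1n^{3/2}}$, with $c_1>0$ independent of $n$.

The matrix in the definition of $\Delta_n$ represents the linear map $a\mapsto(\int f^ad\mu_i)_i$, which sends $\Omega_\rho$ into $[-1,1]^n$. Its determinant is thus at most $2^n/\vol\Omega_\rho\leq C_ne^{-c_0c_1n^{3/2}t}$ in absolute value.
\end{proof}

\end{document}
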